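\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,geometry,enumitem}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Main}{Theorem}
\DeclareMathOperator{\turn}{turn}

\title{Two-dimensional Artin groups are biautomatic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every two-dimensional Artin group is biautomatic. No further condition on the edges labeled $2$ and no orientation of the defining graph is needed. In particular, all Artin groups with three generators are biautomatic. The normal forms are cheapest paths in a weighted graph built from the Cayley complex, and we compare them inside non-positively curved disc diagrams.
\end{abstract}

\section{Introduction}

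One way to gain control over an infinite group is to find normal forms which behave like geodesics in a non-positively curved space. Biautomaticity \cite{ECHLPT} makes this precise: the normal forms are recognized by a finite automaton, and two of them stay close whenever their endpoints are close. A biautomatic group $G$ has the following properties:
\begin{enumerate}
\item $G$ is semihyperbolic \cite{AloBri}.
\item The centralizer of a finite subset of $G$ is biautomatic and undistorted \cite{GerSho2}.
\item $G$ has at most quadratic Dehn function and solvable Conjugacy Problem \cite{ECHLPT}.
\end{enumerate}

Let $\Gamma$ be a finite simple graph with edges labeled by integers $\geq 2$. The \textit{Artin group} $A_\Gamma$ is generated by the vertices of $\Gamma$, with one relation $[aba\dots]_m=[bab\dots]_m$ between alternating words of length $m$ for each edge $\{a,b\}$ labeled $m$. We call $A_\Gamma$ \textit{two-dimensional} if
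$$\frac1p+\frac1q+\frac1r\leq 1\quad\text{for every triangle of $\Gamma$ with labels } p,q,r.$$
By \cite{ChaDav} this means that its cohomological dimension is at most two.

Which Artin groups are biautomatic? This is known for spherical type \cite{Charney} and for type FC \cite{HuaOsa3}. In dimension two the main tool has been systolicity, which implies biautomaticity \cite{JanSwi}. Brady and McCammond \cite{BraMcC} and Soergel \cite{Soergel} obtain systolic complexes when $\Gamma$ admits a suitable orientation, and Haettel and Huang \cite{HaeHua} extend this approach to further groups by means of Garside structures. Huang and Osajda \cite{HuaOsa1} prove systolicity when no triangle of $\Gamma$ has a label $2$ and no square has three. None of these results applies once $\Gamma$ contains a triangle $(2,p,q)$ with $\frac1p+\frac1q\leq\frac12$. For general two-dimensional Artin groups, Huang and Osajda \cite{HuaOsa2} prove property 3 above, and they point out that biautomaticity is much harder to obtain in their setting. Geodesics in these groups can be found by rewriting \cite{BCHMR}, and the corresponding Coxeter groups are biautomatic \cite{MOP}. We settle the two-dimensional case.

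\begin{Main}[Theorem \ref{main}]
Every two-dimensional Artin group is biautomatic.
\end{Main}

This includes the affine group of type $\widetilde G_2$. It also includes the groups $(2,p,q)$ with $p,q$ odd of Brady and Crisp \cite{BraCri}, which act geometrically on no CAT(0) $2$-complex. Combined with Charney's theorem it gives

\begin{Main}[Corollary \ref{three}]
Every Artin group with at most three generators is biautomatic.
\end{Main}

We do not construct a non-positively curved space for the group. Instead we consider paths, called routes, which cross the cells of the Cayley complex in finitely many directions. A route pays its length in a polygonal norm, and a large toll for each change of direction. In Section 3 we fill closed routes by non-positively curved discs. Such a disc need not contain the route exactly, but each failure produces a definite amount of negative curvature, so the tolls pay for the errors. In Section 4 we break ties between cheapest routes lexicographically and show that the disc between two of the chosen routes is thin. Section 5 deduces the theorems.

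Several ingredients come from earlier work. Grouping the cells of a diagram into regions with two generators goes back to Appel and Schupp \cite{AppSch}. Our metric on diagrams is a form of the one of Huang and Osajda \cite{HuaOsa2}; see also \cite{BMS}. The rule for breaking ties is in the spirit of the exclusion of postponed turns by Gersten and Short \cite{GerSho1}.

\section{Preliminaries}

Fix a two-dimensional Artin group $G=A_\Gamma$. Free groups are biautomatic, so we assume that $\Gamma$ has an edge. The letter $C$ denotes positive constants which depend only on $\Gamma$ and may change from line to line.

A group is \textit{biautomatic} if there are a finite alphabet mapping to the group, a regular language $\mathcal L$ mapping bijectively onto the group, and a constant $k$ with the following property. If two paths in the Cayley graph are labeled by words of $\mathcal L$, and both their starting points and their endpoints are at distance at most $1$, then at each time they are at distance at most $k$. Letters may represent the identity.

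We use the combinatorial Gauss--Bonnet formula \cite{McCWis}. Assign arbitrary real angles to the corners of a van Kampen diagram. The curvature $\kappa$ of a face is $2\pi-\sum(\pi-\text{angle})$. The curvature of a vertex which the boundary path visits $r\geq0$ times is $(2-r)\pi-\sum\text{angle}$. Then the curvatures add up to $2\pi$.

\subsection{Tubes}

For each edge $\{a,b\}$ of $\Gamma$, with label $m$, add a generator $\Delta_{ab}$ and replace the Artin relation by $\Delta_{ab}=[aba\dots]_m$ and $\Delta_{ab}=[bab\dots]_m$. Let $X$ be the Cayley complex of this presentation. Edges labeled by some $\Delta_{ab}$ are \textit{long}, the others are \textit{short}. The \textit{height} is the homomorphism $G\to\mathbb Z$ sending each vertex of $\Gamma$ to $1$, extended affinely over edges. We give each cell the shape of one half of a regular $2m$-gon with unit sides, the long edge being a diameter. When $m$ is understood we write
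$$\mu=\pi/m,\qquad \beta=(\pi-\mu)/2.$$

Let $m\geq3$. A \textit{tube} of type $\{a,b\}$ is the union of the cells along a bi-infinite path labeled $\dots abab\dots$. We number its vertices by height. It has short edges $(i,i+1)$, long edges $(i,i+m)$ and one cell for each long edge. An \textit{axis} is a bi-infinite line of long edges in a tube. We call the direction of the axes \textit{vertical}. Each axis lies in exactly two tubes, and a short edge lies in at most one tube of each type with $m\geq 3$. For $m=2$ we call each cell a tube by itself, and there are no axes.

Write $s^\pm$ and $l^\pm$ for a short or long edge traversed upwards or downwards. A path in a tube \textit{turns} between consecutive edges by
$$s^+s^+:\ \mu,\qquad l^+l^+:\ 0,\qquad s^+l^+,\ l^+s^+:\ \beta,\qquad s^+l^-,\ l^+s^-:\ \pi-\beta,$$
and by the same amounts when all signs are changed. The \textit{tube angle} between two edges is $\pi$ minus this turning.

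\begin{Lemma}\label{link}
Let $f_1,\dots,f_r$, $r\geq2$, be a cyclic sequence of edges at a vertex of $X$, with $f_i\neq f_{i+1}$. Let $\tau_i$ be a tube containing $f_i$ and $f_{i+1}$, with $\tau_i\neq\tau_{i+1}$. Then the tube angles between consecutive edges add up to at least $2\pi$.
\end{Lemma}
\begin{proof}
Suppose all tubes have the same type. If $m\geq3$, all $f_i$ are long and all angles are $\pi$. If $m=2$, the sequence winds around a vertex of a Euclidean tiling.

Otherwise cut the sequence at the edges where the type changes. These edges are short. We claim that a part of type $\{a,b\}$ contributes at least $\pi-\mu$, and at least $\pi$ if its first and last edge have the same label. For $m=2$ this is seen in the tiling. For $m\geq3$ the inner edges of the part are long. If there is none, the labels differ and the angle is $\pi-\mu$. If there is one, the sum is at least $2\beta=\pi-\mu$, and it is $\beta+(\pi-\beta)$ when the labels agree. If there are more, an angle $\pi$ occurs.

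We are done if two parts have equal labels at their ends. Otherwise the parts with different labels trace a closed walk of length at least three in $\Gamma$. Four such parts contribute at least $2\pi$. Three of them form a triangle and contribute at least $3\pi-\pi(\frac1p+\frac1q+\frac1r)\geq2\pi$.
\end{proof}

Take two axes of a tube and list their vertices as $\dots<v_0<v_1<\dots$. The right triangle $v_jv_{j+1}v_{j+2}$ is inscribed in the cell with long edge $(v_j,v_{j+2})$. Gluing these triangles along their \textit{legs} $v_jv_{j+1}$ gives a Euclidean \textit{strip} bounded by the two axes. A leg with $v_{j+1}=v_j+1$ is a short edge. A \textit{tile} is a cell or a triangle of a strip.

We allow a path in a tube to \textit{jump}: it arrives on an axis along a long edge, follows a leg to another axis, and leaves along a long edge in the opposite vertical direction. A jump turns by $\pi$, as it does in the strip. A path is \textit{reduced} if it never backtracks, and $\turn(w)$ denotes its total turning.

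\begin{Lemma}\label{turning}
Let $w$ be a reduced path, possibly with jumps, in a tube with $m\geq3$.
\begin{enumerate}[label=\alph*)]
\item If $w$ is closed and cyclically reduced, then $\turn(w)\geq2\pi$. Equality holds only if $w$ bounds a cell or a union of consecutive triangles of a strip.
\item Suppose $w$ has at least two edges, its first edge $f$ ends at $x$, and its last edge $f'$ starts at $y$. Then the following bounds hold, with congruences modulo $m$.
\begin{center}
\begin{tabular}{c|c|c|c}
row & $f,f'$ & condition & $\turn(w)\geq$\\\hline
1 & $s^+,s^-$ & $y\not\equiv x$ & $\pi+\mu$\\
2 & $s^+,l^+$ & $y<x$ & $2\pi-\beta$\\
3 & $s^+,l^+$ & $y\not\equiv x$ & $\beta+\mu$\\
4 & $s^+,l^-$ & $y\geq x+m$ or $y\equiv x-1$ & $\pi+\beta$\\
5 & $l^+,l^+$ & $y\not\equiv x$ & $2\beta$\\
6 & $l^+,l^+$ & $y<x$ & $\min(2\pi,\pi+(x-y)\mu)$\\
7 & $s^+,s^+$ & $y\equiv x-1$ & $\pi$\\
8 & $s^+,s^+$ & $y\equiv x-1$ and $y<x$ & $2\pi$
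\end{tabular}
\end{center}
\end{enumerate}
\end{Lemma}
\begin{proof}
The path consists of axis segments, separated by runs of short edges or by jumps. Between segments of opposite directions it turns by at least $\pi$, with equality only for a jump or a single short edge. Between segments of the same direction, a run of $j$ edges turns by $2\beta+(j-1)\mu$ if it has that direction too. Otherwise we call the run \textit{contrary}, and it turns by $\pi+j\mu$.

a) If both directions occur, there are two reversals. If not, the contrary runs have total length at least $m$. In both cases the inequality and the case of equality follow.

b) If there is no axis segment, we are in row 7 and $w$ has at least $m$ corners. Suppose there is exactly one. This is impossible in rows 2, 5 and 6. Each short edge other than $f,f'$ adds $\mu$ to the turning at the ends of the segment. There is at least one such edge in rows 1, 3 and 7, and there are at least $m-1$ in rows 4 and 8. In row 8 the segment goes down. As $(m-1)\mu=2\beta$, the bounds follow.

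Suppose there are several axis segments. An initial or final run turns by at least $\beta$, and by at least $\pi-\beta$ if its direction is opposite to that of the adjacent segment. Adding one transition between segments, a reversal if there is one, gives rows 1, 3, 4, 5 and 7. In rows 2, 6 and 8, if some segment goes down, we add all transitions. If none does, the contrary runs have total length at least $x-y$, and at least $m$ in rows 2 and 8. Again the bounds follow.
\end{proof}

Let $P$ be a reduced van Kampen diagram in a tube. An \textit{arc} is a maximal path of interior edges whose inner vertices have degree two. It is a run of fewer than $m$ short edges. We cut each cell along the chords of its arcs, discard the parts cut off, and glue along the chords. From now on $P$ carries this metric, and inner vertices of arcs are forgotten. A boundary vertex, visited once and lying between two distinct edges of $X$, is \textit{tight} if its angle in $P$ equals the tube angle.

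\begin{Lemma}\label{filling}
Interior vertices of $P$ have angle greater than $2\pi$. At a boundary vertex as above the angle is at least the tube angle. A cell all of whose vertices are tight is a tile. If it has an arc, then it and its neighbors are consecutive triangles of a strip.
\end{Lemma}
\begin{proof}
For $m=2$ there are no arcs, so let $m\geq3$. Count short boundary edges as arcs of length one. A corner between arcs of lengths $k,k'$ has angle $\pi-(k+k')\mu/2$. This is at least $\pi/2$, with equality exactly when $k+k'=m$, in which case the cell is a triangle. A corner between an arc and a long edge has angle $\pi/2-k\mu/2$. Around a vertex the arcs go alternately up and down. So an interior vertex has at least four corners. Two adjacent ones cannot both be right angles, since their cells would then cancel.

Consider a boundary vertex with more than one corner. Between two short edges there are at least three corners, and the angle exceeds $\pi$. Between a long and a short edge, two corners give $3\pi/2-(2k+1)\mu/2\geq\pi-\beta$. Between two long edges, three corners give $2\pi-(k+k')\mu\geq\pi$. Any further corner brings the angle above $\pi$. This proves the inequality, and shows that at a tight end of an interior arc every corner between two arcs is a right angle. Each of the two cells along an arc has such a corner at one of its ends, which proves the last claims.
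\end{proof}

\subsection{Leaves}

Let $\eta=\pi/(200n)$, where $n$ is the product of the labels. All angles between chords of a cell, its sides included, are multiples of $100\eta$. A \textit{direction} in a cell is a unit vector whose angle with the sides is a multiple of $\eta$. It is \textit{even} or \textit{odd} according to this multiple. A \textit{sector} is the closed interval between two consecutive directions. We need integer versions of the linear forms which vanish on the directions.

\begin{Lemma}\label{forms}
For each direction $\theta$ in a cell there is an integer valued function $\omega_\theta=-\omega_{\theta+\pi}$ on its vertices with the following properties.
\begin{enumerate}[label=\alph*)]
\item The increment of $\omega_\theta$ along a chord which subtends $k$ short edges is an odd function of the angle from $\theta$ to the chord. This function depends only on $k$ and $m$, and for $k=1$ it does not depend on $m$.
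\item Up to a common factor, the $\omega_\theta$ are as close as we wish to the unit linear forms which vanish on $\theta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Center the $2m$-gon at the origin and put $\omega_\theta(v)=c_m(\arg v-\theta)$. Here $c_m$ is a function on $\eta\mathbb Z/2\pi\mathbb Z$ such that $c_m(-\alpha)=-c_m(\alpha)$, $c_m(\pi-\alpha)=c_m(\alpha)$, and $c_m(\alpha+\frac\pi{2m})-c_m(\alpha-\frac\pi{2m})$ is independent of $m$. These conditions give a). They form a finite homogeneous linear system with integer coefficients, of which $c_m(\alpha)=\sin\alpha/(2\sin\frac\pi{2m})$ is a solution. Take a rational solution close to it and clear denominators.
\end{proof}

Triangulate each polygon inscribed in a cell by chords, and extend $\omega_\theta$ affinely. We choose the approximation so that its level lines make an angle less than $\eta/10$ with $\theta$. The \textit{length} of a path $\alpha$ is
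$$\|\alpha\|=\sum_{\theta \bmod \pi}\int_\alpha|d\omega_\theta|.$$
It is comparable to Euclidean length. Distances always refer to the Euclidean path metric.

Let $\Sigma$ be a possibly singular disc glued from such polygons along matching sides, with angle at least $2\pi$ at interior vertices. A \textit{cone point} is an interior vertex with a larger angle. By Lemma \ref{forms} level lines continue across sides. A \textit{leaf} is a maximal curve obtained in this way which misses the vertices of the polygons and the cone points. A \textit{track} is a leaf at a level in $\frac12+\mathbb Z$. The forms $|d\omega_\theta|$ define a measure on leaves, and $\|\alpha\|$ is the measure of the crossings of $\alpha$ with leaves.

In the Gauss--Bonnet formula we may treat a leaf as a straight line of direction $\theta$, because the small deviations telescope. Similarly, a path which stays in one sector, transported along it, may be treated as a straight line in the middle of that sector. We call such a path \textit{monotone}. It follows that leaves are embedded arcs with ends on $\partial\Sigma$, and that a monotone path crosses each leaf at most once. Hence
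\begin{equation}\label{short}
\text{a monotone path has the least length among the paths in $\Sigma$ with its endpoints.}
\end{equation}
Any two points of a tile are joined by a monotone path. Indeed, a shortest path cannot cross a level line twice, since following the line would be shorter. So all $\omega_\theta$ are monotone along it.

\section{Routes and Disc Diagrams}

\subsection{Routes}

Divide all edges of $X$ and all legs into the same number of equal parts. Choose this number so that tracks cross sides only at the new points, which we call \textit{marked}. From now on an edge of a route or a diagram is an edge of the subdivided graph $X^{(1)}$. The tube angle at a marked point is $\pi$.

A \textit{step} is a monotone path between marked points on different sides of a tile, together with a sector containing it. We identify steps of one tube which have the same endpoints and the same sector. They have the same length. For instance, a step from the first or last short edge of a cell with $m\geq3$ to its long edge is also a step in a triangle of a strip. Note that the vertical segment from a marked point of a leg to the next leg is a step.

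A \textit{passage} is a single step in a cell, or a sequence of steps through consecutive triangles of a strip which starts and ends on $X^{(1)}$. It never ends on the short or long edge where it started. It is a \textit{U-turn} if it starts and ends on the same axis. Let $D$ be a large constant, fixed after Proposition \ref{local}. A \textit{route} is a concatenation of edges and passages such that
\begin{enumerate}[label=\arabic*)]
\item two consecutive passages lie in different tubes,
\item the heights of the two ends of a U-turn differ by at least $D$.
\end{enumerate}
The last passage may be unfinished. Edges and steps are called \textit{moves}.

Given two consecutive steps, unfold their tiles along the common side. Both sectors point across this side, and the \textit{toll} between the steps is the angle between the middles of the sectors, divided by $\eta$. Each edge has toll $100$. We write $t(\gamma)$ for the total toll of $\gamma$.

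The next lemma compares a passage with an arbitrary path in its tube.

\begin{Lemma}\label{passage}
Let $\sigma$ be a passage which is not a U-turn, and let $w$ be a reduced path in its tube, possibly with jumps, with the same endpoints. Let $\phi,\phi'\in(0,\pi)$ be the angles between $w$ and the middles of the first and the last sector of $\sigma$. Then one of the following holds.
\begin{enumerate}[label=\alph*)]
\item $\phi+\phi'-\turn(w)\leq\eta(t(\sigma)-1)$.
\item $\phi+\phi'-\turn(w)\leq\eta\,t(\sigma)$, and some cell, or union of consecutive triangles of a strip, contains $\sigma$ and has $w$ in its boundary.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $m=2$ the path $w$ runs around the cell and the claim is clear. Let $m\geq3$. Let $Q$ be a cell containing $\sigma$ if $\sigma$ is a single step, and the union of its triangles otherwise. If we compute both angles from the middle $\theta$ of the sector of any one step, then $\phi+\phi'$ changes by at most $\eta\,t(\sigma)$.

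Suppose first that $w$ starts and ends on the same side of $\sigma$ in $\partial Q$. Close it up by the arc $w'$ of $\partial Q$ on the other side. Since $Q$ is a Euclidean polygon, $\phi+\phi'=2\pi-\turn(w')$ when computed from $\theta$. By Lemma \ref{turning} a), either a) holds, or the inequality in b) holds and $ww'$ bounds a cell or a part $Q'$ of a strip. Then $Q'$ has $w'$ and both end sides of $\sigma$ in its boundary. If $Q,Q'$ are both cells, then $\sigma$ is a step of $Q'$. If both are parts of strips, it is the same strip and $Q\subset Q'$. Otherwise $w'$ has a single corner, of angle $\beta$, and $\sigma$ is a step in the triangle at this corner. So b) holds.

Now suppose that $w$ starts and ends on opposite sides of $\sigma$. It suffices to find a step for which $\phi+\phi'<\turn(w)$, as both sides are multiples of $\eta$. We use the notation of Lemma \ref{turning} b), and we freely reverse $\sigma$ or turn the tube upside down.

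Let $Q$ be a cell. The step crosses the line of the chord $xy$, so $\phi+\phi'$ is smaller than the turning of the path $f,xy,f'$ in $Q$. This turning is $\pi+\mu$ if both ends are on short edges, and $2\pi-\beta$ if one is on the long edge. Rows 1 and 2 apply.

Let $Q$ lie in a strip, and measure $\theta$ from the upward vertical. Suppose both ends are on axes. We may assume $f=f'=l^+$, so $\phi+\phi'=2\theta$. If $y>x$, the step crossing the leg which goes up from $x$ has $\theta<\beta$. If $x-m<y<x$, the step crossing the leg $yx$ has $2\theta<\pi+(x-y)\mu$. If $y<x-m$, we use $\phi+\phi'<2\pi$. Rows 5 and 6 apply.

Finally let $\sigma$ start on the short edge $(0,1)$ and lie above it. Count $\theta$ positively towards the axis through $1$. The upward legs have directions $\beta$ and $-\mu/2$. In each case below, the bound on $\theta$ holds for a step at the first side, the last side or a leg crossed by $\sigma$.
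\begin{center}
\begin{tabular}{l|c|c|c|c}
$\sigma$ ends on & $f,f'$ & $\phi+\phi'$ & bound & row\\\hline
the axis through $0$, $y=0$ & $s^+,l^+$ & $\beta-2\theta$ & $\theta>\beta-\pi$ & 2\\
the axis through $0$, $y>0$ & $s^+,l^+$ & $\beta-2\theta$ & $\theta>-\mu/2$ & 3\\
the axis through $0$ & $s^-,l^-$ & $2\pi-\beta+2\theta$ & $\theta<0$ & 2\\
the axis through $1$ & $s^+,l^-$ & $\pi+\beta-2\theta$ & $\theta>0$ & 4\\
the axis through $1$ & $s^-,l^+$ & $\pi-\beta+2\theta$ & $\theta<\beta$ & 4\\
a short edge & $s^+,s^+$ & $2\beta-2\theta$ & $\theta>-\mu/2$ & 7\\
a short edge & $s^-,s^-$ & $2\pi-2\beta+2\theta$ & $\theta<\beta$ & 8
\end{tabular}
\end{center}
This gives a) in all cases.
\end{proof}

\subsection{Discs}\label{discs}

Consider a closed path made of edges and passages, in which consecutive passages lie in different tubes. Add to $X^{(1)}$ one new edge for each of these passages, and regard it as a part of the corresponding tube. Attach a face to every simple cycle in a tube. The resulting complex is simply connected. Choose a van Kampen diagram $\mathcal D$ for our path in which the sum of the perimeters of the faces is least. Two faces with a common edge lie in different tubes, since otherwise we could delete this edge and decompose the resulting closed path into simple cycles. So the new edges occur only on $\partial\mathcal D$, each in one face.

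Give a corner between two edges its tube angle, a corner between an edge and a passage the angle $\phi$ of Lemma \ref{passage}, and a corner between two passages the angle $0$. Then:
\begin{enumerate}[label=(G\arabic*)]
\item Interior vertices and cut vertices have curvature at most $0$, by Lemma \ref{link}.
\item A vertex between consecutive passages has curvature at most $\eta$ times the toll there. Indeed, if it is not a cut vertex, then either the two faces share an edge at this vertex or there is a corner of angle $\pi$ between them.
\item Any other vertex has curvature at most $\pi$.
\end{enumerate}

Next we subdivide each face $F$. For each passage $\sigma$ in $\partial F$ choose a simple edge path $\bar\sigma$ in the tube with the same endpoints, its \textit{shadow}. It consists of a segment, possibly trivial, of an axis of the strip of $\sigma$, and of at most $C$ other edges. So $\|\bar\sigma\|\leq\|\sigma\|+C$. The shadow of a U-turn is the axis segment between its ends, and then $\|\bar\sigma\|\leq\|\sigma\|$. If $\sigma$ has more than ten steps we also require the following. If $\sigma$ starts on an axis, the axis segment starts at the same point. If $\sigma$ starts on a short edge, then $\bar\sigma$ leaves in the direction not taken by $\partial F$, and the axis segment starts at the end of this short edge.

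Replace the passages of $\partial F$ by their shadows. Freely reduce this loop, fill it by a reduced diagram in the tube, and put the cancelled edges back as trees. Call the result $P$, with the metric of Lemma \ref{filling}. Then $F$ is the union of $P$ and of one \textit{bigon} $B_\sigma$ between each $\sigma$ and $\bar\sigma$. As $\partial F$ is simple, all cut vertices of $P$ lie on shadows. At a vertex of a shadow we choose the angle of the bigon so that the total angle inside $F$ is the old angle of $F$, or $2\pi$ if the vertex is interior to $F$. If several bigons meet there, they share equally. Lemma \ref{filling} gives:
\begin{enumerate}[label=(G\arabic*),start=4]
\item The angle of a bigon is at most $\pi$ at marked points and at inner vertices of the axis segment, and at most $2\pi$ elsewhere.
\end{enumerate}
Hence $\kappa(B_\sigma)\leq C_1$ for a constant $C_1$. The \textit{excess} of a vertex of $P$ which lies on no shadow is its angle minus the tube angle, or minus $2\pi$ if it is interior. It is a non-negative multiple of $100\eta$, and it is subtracted from the curvature of the vertex.

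Let $\Sigma$ be the subdivided diagram with the bigons and the new edges removed. By Lemmas \ref{link} and \ref{filling} its interior vertices have angle at least $2\pi$, so it has leaves. Away from $\partial\Sigma$ and from cone points all vertices are tight. There a track crosses only tiles, and it runs like a route with toll $0$.

\begin{Proposition}\label{local}
There is a constant $C_2$, independent of $D$, with the following property. Call $\sigma$ \textit{isolated} if no other shadow is within distance $2C_2$ of $\bar\sigma$ in $P$. After modifying the subdivision, each isolated passage $\sigma$ is of one of three kinds.
\begin{enumerate}[label=\alph*)]
\item It is a U-turn, and $\kappa(B_\sigma)\leq\eta\,t(\sigma)$.
\item It is \textit{flat}: it runs through tiles of $\Sigma$, and $\kappa(B_\sigma)\leq\eta\,t(\sigma)$.
\item It is \textit{defective}: $\kappa(B_\sigma)-E\leq\eta(t(\sigma)-1)$, where $E$ is the total excess within distance $C_2$ of $\bar\sigma$ in $P$.
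\end{enumerate}
Only the shadows of flat passages are modified.
\end{Proposition}
\begin{proof}
For a U-turn, the angles of $B_\sigma$ at its two ends are at most the angles between $\sigma$ and $\bar\sigma$. Their sum is at most $\eta\,t(\sigma)$, and (G4) gives a).

Let $\sigma$ be another isolated passage. Cut $P$ along every arc whose two ends lie on no shadow and are tight vertices between two long edges. Let $P_0$ be the piece containing $\bar\sigma$. By Lemma \ref{filling}, away from shadows and from vertices of positive excess, $P$ is a chain of triangles of a strip. So a shortest path of length $C$ in such a part crosses an arc along which we have cut. For large $C_2$ it follows that either $E\geq C_1+\eta$, which gives c), or $P_0$ lies within distance $C_2$ of $\bar\sigma$.

In the second case $B_\sigma\cup P_0$ is bounded by $\sigma$ and a reduced path $w$, whose jumps are the cuts. By Gauss--Bonnet, $\kappa(B_\sigma)$ minus the excess in $P_0$ equals $\phi+\phi'-\turn(w)$. In case a) of Lemma \ref{passage} we get c). In case b) we replace $P_0$ by the polygon given there, and $\bar\sigma$ by the rest of its boundary. There is then no excess in $P_0$, and we get b). The pieces $P_0$ of different passages are disjoint, so these modifications do not interfere.
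\end{proof}

The \textit{trace} of a part of $\partial\mathcal D$ is the path in $\Sigma$ which follows its edges, its flat passages, and the shadows of its other passages. It stays within distance $C$ of $\partial\Sigma$. In a Gauss--Bonnet count we may cut $\Sigma$ along a flat passage and drop its bigon. This does not change the total curvature along the passage, its ends included.

We now fix $D$. It is so large that two passages of one tube, whose heights are everywhere at least $D/2$ apart, have shadows more than $5C_2$ apart in any $P$. From now on $C$ may depend on $D$.

\begin{Lemma}\label{return}
Let $\sigma_1\dots\sigma_r$, $r>1$, be consecutive passages of a route, where $\sigma_1$ and $\sigma_r$ may be incomplete. Suppose the total toll is less than $100$ and $\sigma_1,\sigma_r$ lie in the same tube $\tau$. Then, up to turning $\tau$ upside down, the height increases along every step of $\sigma_1$ and $\sigma_r$, and it increases by at least $D$ from the end $p$ of $\sigma_1$ to the start $p'$ of $\sigma_r$.
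\end{Lemma}
\begin{proof}
We use induction on $r$. If an intermediate passage lies in $\tau$, we apply the hypothesis twice. So assume none does. Close up $\gamma=\sigma_2\dots\sigma_{r-1}$ by one more new edge $\zeta$ of $\tau$, and build the diagram as above, without subdividing the face of $\zeta$. By induction all passages of $\gamma$ are isolated. If $p=p'$ we omit $\zeta$, and (G1)--(G3) and Proposition \ref{local} give the contradiction $2\pi\leq\pi+\eta\,t(\gamma)$.

The face of $\zeta$ is bounded by $\zeta$ and an edge path $w$ from $p$ to $p'$. Give it the angle $0$ at $p$ and $p'$, so that its curvature is $-\turn(w)$. Let $\alpha,\alpha'$ be the total angles at $p,p'$. Gauss--Bonnet shows that $p,p'$ are not cut vertices and that
$$\turn(w)+\alpha+\alpha'\leq\eta\,t(\gamma)<100\eta.$$
So $w$ lies in an axis or in a single short or long edge. The same count leaves no room for an additional corner of angle $\pi$ at a vertex of $w$.

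Suppose $w$ is not in an axis. Then the face of $\sigma_2$ runs along $w$ until it reaches the end of a passage. This is not $\sigma_2$, which does not return to its first edge. So two passages of $\gamma$ in one tube touch the same edge, contrary to the induction hypothesis.

So $w$ lies in an axis, say going up. Both $\sigma_2$ and $\sigma_{r-1}$ lie in the other tube through this axis. If they are equal, they form a U-turn, and otherwise induction applies. In both cases $w$ climbs by at least $D$. By the bound on $\alpha$ and $\alpha'$, all sectors of $\sigma_1$ and $\sigma_r$ make an angle less than $100\eta\leq\mu/2$ with the upward vertical. A step between the long edge $(0,m)$ of a cell and a short edge other than the first or last one crosses both chords $(0,m-1)$ and $(1,m)$, so it cannot be that steep. Hence all steps of $\sigma_1$ and $\sigma_r$ lie in triangles. They point between the two upward legs, so the height, extended affinely over the triangle, increases.
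\end{proof}

Call two steps of a route $\gamma$ \textit{close} if they lie in different passages of one tube and have endpoints whose heights differ by less than $D$. Take the first step which is close to a later one, and the last step close to it. Remove both and everything between them, and fill the gap with at most $C$ moves: leave the current strip, follow edges of the tube, and enter the next strip. Continue in this way after the gap. We call the result $\gamma^*$. Its passages in any one tube have heights at least $D/2$ apart. By Lemma \ref{return} each removed part has toll at least $100$. So if a part of $\gamma$ has toll $t$, the corresponding part of $\gamma^*$ has toll at most $C(t+1)$ and is longer by at most $C(t+1)$.

\section{Minimal Routes}

Let $M$ be an integer which is large compared with the constants $C$. These never depend on $M$. The \textit{cost} of a route is
$$\|\gamma\|+M\,t(\gamma).$$
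After rescaling, all costs are integers.

The group $G$ acts freely on moves, with finitely many orbits. Let a step have a sector bounded by the even direction $e$ and the odd direction $d$. Its \textit{key} is $\infty$ if it is parallel to $d$, that is, if $\omega_d$ is constant on it. Otherwise its key is the absolute increment of $\omega_e$. Fix a total order on the orbits of moves in which steps with smaller keys come first. Order the routes from a given vertex first by cost and then lexicographically.

The conditions on a route involve only a bounded number $n_0$ of consecutive moves. The \textit{state} of a route consists of its endpoint and of those of its last $n_0$ moves which come after its last edge. A route starting at a vertex of $X$ is \textit{minimal} if it is the least route with its starting point and its state. Prefixes of minimal routes are minimal.

One can leave or enter a strip through either axis in at most two steps. This gives the following remark.
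\begin{enumerate}[label=(S)]
\item One can pass from a point of one route to a point of another, at distance $r$ from it, and continue along the second route to its final state, at an additional cost of at most $CM(r+1)$.
\end{enumerate}

\begin{Lemma}\label{slide}
Suppose a step $s$ of a minimal route ends on an axis. Suppose the next passage contains four consecutive vertical steps with the same sector, more than $C$ moves away from its ends. Then the sector of $s$ does not contain the direction of these steps.
\end{Lemma}
\begin{proof}
Assume it does. As in the proof of Lemma \ref{return}, $s$ lies in a triangle of a strip. A conjugate $z$ of $\Delta_{ab}^{\pm2}$ translates both tubes through the axis by $2m$ in the given direction. Insert four vertical steps before $s$, with the sector of $s$. Translate by $z$ the part of the route from $s$ up to the four given steps, and delete these. The state is unchanged and the cost does not increase. The first new step has key $0$, while $s$ has a positive key. This contradicts minimality.
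\end{proof}

For the rest of this section, $\gamma_0$ and $\gamma_1$ are routes between the same two vertices of $X$. Each is obtained from a minimal route by adding at most $C$ moves at both ends, and each starts and ends with an edge. We apply Section \ref{discs} to the closed path formed by $\gamma_0^*$ and $\gamma_1^*$. The boundary of $\Sigma$ consists of two corresponding paths $c_0,c_1$ from a point $x$ to a point $y$. The \textit{depth} of a point is its distance from $\partial\Sigma$. We want to bound the depth. A vertex is \textit{singular} if it has positive excess, or if (G1), (G2) or the bound $\pi$ in (G4) is strict there. Cone points are singular.

Let $K_1$ be large compared with $M$. Let $\lambda$ be an arc with both ends on $c_0$, and let $H$ be the part of $\Sigma$ between $\lambda$ and $c_0$. Assume that $\lambda$ is a leaf, or consists of two leaf segments which meet at an angle $\pi-\eta$ in $H$. Let $I$ be a maximal subarc of $\lambda$ whose points have distance at least $K_1$ from $c_0$ in $H$. Assume that $I$ contains the corner of $\lambda$, if there is one, and a point of depth at least $CK_1$. Join the ends of $I$ to $c_0$ by shortest paths in $H$, the \textit{connectors}. By \eqref{short} they are disjoint. The region $T$ bounded by $I$, the connectors and the trace of $\gamma_0^*$ is a \textit{cap}. Its \textit{waste} $W$ is the measure of the maximal leaf segments in $T$ which have no end on $I$. Since $I$ is monotone,
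\begin{equation}\label{waste}
\|\partial T\setminus I\|=\|I\|+2W.
\end{equation}

\begin{Lemma}\label{cap}
There is a constant $K_2$ which bounds, for every cap, the waste, the number of singular vertices, the toll $t$ of the part of $\gamma_0$ along the cap, and the number of passages along it which are not flat.
\end{Lemma}
\begin{proof}
We first apply Gauss--Bonnet to the cap with its bigons added. The arc $I$ turns by at most $\eta$. The connectors have Euclidean length $K_1$, so they pass through at most $CK_1$ polygons and vertices. Each of these vertices contributes at most $\pi$ minus the excess of its corners in the cap. Call a passage exceptional if a connector ends at its shadow or passes through the $2C_2$-neighborhood of its shadow in $P$. By the construction of $\gamma_0^*$ there are at most $CK_1$ of these, and each contributes at most $C$. The other passages are isolated, and the excess used for them in Proposition \ref{local} lies in the cap and is used only once. If $N$ of them are defective, we obtain $2\pi\leq C(t+K_1)-\eta N$. So
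\begin{equation}\label{count}
N\leq C(t+K_1).
\end{equation}
Repeat the count with the bound $C_1$ for defective passages. Each singular vertex now lowers the sum by at least $\eta$, so their number is also at most $C(t+K_1)$. Each U-turn has positive toll. It remains to bound $t$ and $W$. By \eqref{waste} and \eqref{count}, the part of $\gamma_0$ along the cap has cost at least
\begin{equation}\label{lower}
\|I\|+2W+Mt-C(t+K_1).
\end{equation}

Let $r$ be a constant which is large compared with the diameters of the cells. Consider the points of $I$ which are within distance $r$, in $H$, of a cone point of $H$. Choose a maximal $Cr$-separated set of them, and let $k$ be its size. Remove from $I$ bounded neighborhoods of these $k$ points, of the ends and of the corner. Along each remaining interval the $r$-neighborhood of $I$ in $H$ is Euclidean. It contains a parallel track which crosses only tiles and is longer than the interval by at most $C$. Joining these tracks to each other and to $\gamma_0$ by (S), we see from minimality that \eqref{lower} is at most
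\begin{equation}\label{upper}
\|I\|+CM(k+K_1).
\end{equation}

Halfway between each two consecutive chosen points on the same leaf segment of $I$, erect a perpendicular leaf segment of Euclidean length $K_1/2$ in $H$. At least $k-CK_1$ of them lie in $T$. Consider the leaves which cross the outer half of such a perpendicular at a right angle. They have measure at least $K_1/C$. They do not meet the leaf on which the perpendicular stands, since there is no triangle with two right angles. They even stay at distance $K_1/C$ from it, because the leaves through the inner half lie in between. If one of them met a second perpendicular on the same segment at a right angle, or met the other segment of $I$, we would get a quadrilateral containing a cone point. Its exterior angles would add up to at most $2\pi$, contrary to Gauss--Bonnet. So these leaves contribute to the waste, each for at most two perpendiculars, and
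$$W\geq K_1(k-CK_1)/C.$$
As $K_1$ is large compared with $M$, this gives $CMk\leq W+CMK_1$. Comparing \eqref{lower} and \eqref{upper} we get $W+(M-C)t\leq CMK_1$.
\end{proof}

The same holds with $c_1$ in place of $c_0$.

\begin{Lemma}\label{deep}
There is a constant $K_3$ such that every leaf through a point of depth at least $K_3$ separates $x$ from $y$, and no cone point has depth greater than $K_3$.
\end{Lemma}
\begin{proof}
Suppose such a leaf has both ends on $c_0$, or both on $c_1$. It defines a cap. A perpendicular of Euclidean length $K_3/2$ near the deep point lies in the cap, and the leaves crossing it at a right angle give $W\geq K_3/C$. For large $K_3$ this contradicts Lemma \ref{cap}.

Let $v$ be a deeper cone point. For each direction $\theta$ at $v$, take a leaf which crosses the ray $\theta$ at a right angle very close to $v$. Let $H_\theta$ be its side not containing $v$. It contains exactly one of $x,y$. The cone angle is at least $2\pi+\eta$, so Gauss--Bonnet shows that $H_\theta$ is disjoint from both $H_{\theta+\pi}$ and $H_{\theta+\pi+\eta}$. These two therefore contain the same one of $x,y$. Going around $v$, all $H_\theta$ contain the same point. This is a contradiction.
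\end{proof}

\begin{Proposition}\label{thin}
The depth in $\Sigma$ is bounded by a constant which depends only on $\Gamma$.
\end{Proposition}
\begin{proof}
Let $z$ be a generic point of very large depth. By Lemma \ref{deep} a very large ball around $z$ is Euclidean. The leaves through $z$ cut $\Sigma$ into regions, one for each sector at $z$, and $x$ and $y$ lie in opposite ones. Let the sector of $y$ be bounded by the even direction $e$ and the odd direction $d$. The rays from $z$ along leaves in the directions $-e$ and $d$ end on the same $c_i$, say on $c_0$. They define a cap $T$. Orient $\Sigma$ so that $d=e+\eta$, and give the sector $[e+i\eta,e+(i+1)\eta]$ the \textit{index} $i$.

\medskip
\textit{Step 1: choice of a path $L$.} Let $z'\in T$ be a point of the ball where tracks of directions $e$ and $d$ cross. The rays from $z'$ in the directions $-e$ and $d$ do not meet $I$. Let $p$ and $q$ be the points where they first meet $\partial T$, and let $L$ be the monotone path $pz'q$. We transport indices along $L$.

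Fix a constant $R$ much larger than all $C$. A set of bounded diameter meets only boundedly many of the parallel tracks, while the number of available tracks grows with the depth of $z$. So by Lemma \ref{cap} we can keep $L$ at distance at least $R$ from $I$, the connectors, the singular vertices, the places where $\gamma_0^*$ pays a toll, and the ends of the passages which are not flat. A passage with bounded toll has boundedly many steps which are not vertical. So we can also assume that, if $p$ or $q$ lies on the shadow of a passage which is not flat, then the corresponding steps are vertical for a distance $R$.

We claim that we can further assume that all steps and axis edges of the trace near $p$ and $q$ point into the closed sector $[e,d]$. The leaf of direction $e$ through $p$ cuts off a triangular part of $T$, whose other sides lie in the trace and in the segment of $I$ of direction $d$. Suppose a step or edge near $p$ does not point into $[e,d]$. Then either leaves of direction $e$ enter $T$ through it backwards, or leaves of direction $d$ enter $T$ through it forwards. In the first case they run away from their only crossing with $I$. In the second case they return to the trace or enter the triangular part, which by Gauss--Bonnet they can leave only through the trace. So each such step or edge adds at least $1/C$ to the waste. Hence this happens for only boundedly many choices of the track. The argument at $q$ is symmetric, and the claim follows.

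An axis has an even direction, and the trace crosses $e$ at $p$. So $p$ lies on a flat passage, in a step of index $i\in\{0,1\}$. The point $q$ lies either on a flat passage, in a step of index $j\in\{-1,0\}$, or on the axis segment of a shadow, which there has direction $e$.

\medskip
\textit{Step 2: two estimates.} Let $t$ be the toll of $\gamma_0$ between $p$ and $q$, and let $N$ be the number of defective passages lying entirely between them. Apply Gauss--Bonnet to the region between $L$ and $\gamma_0^*$, as in Lemma \ref{cap}. There are no connectors, so $N\leq C(t+1)$. By \eqref{short} this part of $\gamma_0$ costs at least $\|L\|+Mt-C(t+1)$. Since $M$ is large, minimality gives:
\begin{enumerate}[label=(A)]
\item If this part of $\gamma_0$ can be replaced by one of length at most $\|L\|+C$ and toll $t'\leq3$, then $t\leq t'$.
\end{enumerate}
If $t<100$, then $\gamma_0^*$ agrees with $\gamma_0$ between $p$ and $q$ and has no edge there. Suppose moreover that $q$ lies on a flat passage. The region has the angles $(i+\frac12)\eta$ at $p$, $\pi-\eta$ at $z'$ and $(\frac12-j)\eta$ at $q$. So (G1), (G2) and Proposition \ref{local} give
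\begin{equation}\label{exact}
t\geq i-j+N.
\end{equation}

\medskip
\textit{Step 3: $q$ lies on a flat passage.} Follow $\gamma_0$ until it leaves the track through $p$, then follow $L$ to $q$, then $\gamma_0$ again. Cut the new part into steps at the sides of the tiles and give these steps the index $0$. This is a route with the same final state. A new U-turn would have to reach a place where $\gamma_0$ pays a toll, so it satisfies condition 2) by the choice of $R$. The new toll is $i-j$. By (A) and \eqref{exact} we get $t=i-j$ and $N=0$. So the trace of the replaced part is not longer than that part, and by \eqref{short} the new route costs at most as much as $\gamma_0$.

The two routes first differ at the step $s$ of $\gamma_0$ which passes beyond the track through $p$. The new step starts at the same point, ends on the track, and is not parallel to $d$. If $i=1$, then $s$ is parallel to $d$. If $i=0$, then $s$ has a larger increment of $\omega_e$. In both cases the new step has the smaller key. This contradicts minimality.

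\medskip
\textit{Step 4: $q$ lies on an axis $Z$, in the shadow of a passage $\sigma$ which is not flat.} Let $\tau$ be the tube of $\sigma$ and $\tau'$ the other tube through $Z$. We first show that $t\leq i+2$. Leave $\gamma_0$ at $p$ and follow $L$ to $Z$, with toll $i$. If $L$ arrives through $\tau'$, cross $Z$ into the strip of $\sigma$. If it arrives through $\tau$, cross $Z$ into a strip of $\tau'$, go vertically for a height between $D$ and $2D$, change to the index $-1$, and follow a track back across $Z$ into the strip of $\sigma$. In both cases continue until we reach the vertical steps of $\sigma$, and join them with toll at most $1$. The length after $L$ is at most $C$, so (A) gives $t\leq i+2\leq3$.

Let $u$ be the start of $\sigma$ and $F$ its face. We repeat the count which gave \eqref{exact}, using the part of $B_\sigma$ between $u$ and $q$. There are three cases.

\begin{enumerate}[label=\roman*)]
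\item \textit{$u$ lies on a short edge.} By the choice of $\bar\sigma$ and Lemma \ref{filling}, the angles of $B_\sigma$ are at most those it would have if the strip of $\sigma$ lay in $\Sigma$ along $\bar\sigma$. A smaller angle, or a vertex of positive excess next to $\bar\sigma$ in $F$, would add $100$ to the right side of \eqref{exact}. As $t\leq3$, all these vertices are tight. By Lemma \ref{filling} the cells along $\bar\sigma$ form the strip which has the short edge through $u$ as a leg. This is the strip of $\sigma$. So $\sigma$ runs in $\Sigma$ from $u$ until after it meets $L$, and Step 3 applies.

\item \textit{$u\in Z$, and $\partial F$ leaves $u$ in the direction of $\bar\sigma$.} Now the angles of $B_\sigma$ are at most those it would have if $\bar\sigma$ ran along $\partial F$, with the strip of $\sigma$ attached on the outside. At a vertex where $\bar\sigma$ left $\partial F$, or where $\partial F$ turned, we would again gain $100$. So $\bar\sigma\subset\partial F$ until after $q$, and the tiles along it lie in $\tau'$. Attach this part of the strip of $\sigma$ to $\Sigma$. By Lemma \ref{link} the new interior vertices have angle at least $2\pi$. Extend $L$ until it meets $\sigma$, and apply Step 3.

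\item \textit{$u\in Z$, and $\partial F$ leaves $u$ in the opposite direction.} By (G4) the count is at least as favorable as if the strip of $\sigma$ lay on the inner side of $Z$. In this picture the step before $u$ crosses $Z$ inwards, so it has an index $i'\leq-1$. By Lemma \ref{slide}, $i'\leq-2$. The count shows that the toll from $p$ to this step is at least $i-i'\geq i+2$. A further toll of at least $1$ is needed to reach the vertical steps of $\sigma$. So $t\geq i+3$.
\end{enumerate}
Each case gives a contradiction.
\end{proof}

\begin{Theorem}\label{fellow}
Let two minimal routes have starting points at distance at most $C$ and endpoints at distance at most $C$. When parametrized by cost, they stay at a distance bounded in terms of $\Gamma$.
\end{Theorem}
\begin{proof}
Extend them to $\gamma_0$ and $\gamma_1$ as above. By Proposition \ref{thin}, $\Sigma$ is the union of closed neighborhoods of $c_0$ and $c_1$ of a bounded radius. Both are connected and $\Sigma$ is simply connected, so their intersection is connected. It contains $x$ and $y$. Distances in $\Sigma$ bound distances in $X$ up to a constant factor. So there is a sequence of pairs of nearby points of $\gamma_0$ and $\gamma_1$ which moves from the start to the end by bounded jumps. By (S) and minimality, a part of $\gamma_0$ with nearby ends has bounded cost. Hence every point of $\gamma_0$ is near a point of $\gamma_1$. By (S) and minimality again, the costs of reaching these two points differ by a bounded amount.
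\end{proof}

\section{Applications}

The passage from Theorem \ref{fellow} to a regular language follows the usual argument for shortlex structures in \cite[Section 2.5]{ECHLPT}.

\begin{Theorem}\label{main}
Every two-dimensional Artin group is biautomatic.
\end{Theorem}
\begin{proof}
The states are the vertices of a directed graph whose edges are the permitted moves. Each edge has a positive integer cost, and $G$ acts freely with finite quotient. Assign equivariantly to each state a nearby vertex of $X$, namely the endpoint itself if it is a vertex. Take one letter for each orbit of edges, representing the resulting displacement in $G$, and one letter representing the identity. Encode a move of cost $k$ by its letter followed by $k-1$ identity letters. The codes of routes starting at $1$ form a regular language, and the length of a code is the cost of the route.

Suppose a route is not minimal, and let $\gamma$ be its shortest prefix which is not minimal. Then $\gamma$ is a minimal route followed by one move. By Theorem \ref{fellow} it stays within a uniform distance $K$ of the minimal route with the same state. So a route is minimal if and only if none of its prefixes stays within distance $K$ of a smaller route with the same start and state. A finite automaton which reads two codes simultaneously can check this relation. It stores the orbits of the two states, the difference of the two positions in $G$, and the result of the lexicographic comparison. Regular languages are closed under projection and complement, so the codes of minimal routes form a regular language.

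Let $\mathcal L$ consist of the codes of those minimal routes from $1$ which end at a vertex of $X$. Such a route is empty or ends with an edge, so its state is just its endpoint. Thus $\mathcal L$ is regular and contains exactly one word for each element of $G$. Theorem \ref{fellow} gives the required bound for paths with nearby starting points and nearby endpoints.
\end{proof}

\begin{Corollary}
Every two-dimensional Artin group is semihyperbolic, and the centralizers of its finite subsets are biautomatic and undistorted.
\end{Corollary}
\begin{proof}
This holds for all biautomatic groups, by \cite{AloBri} and \cite{GerSho2}.
\end{proof}

\begin{Corollary}\label{three}
Every Artin group with at most three generators is biautomatic.
\end{Corollary}
\begin{proof}
If the group is not two-dimensional, then $\Gamma$ is a triangle with $\frac1p+\frac1q+\frac1r>1$. The associated Coxeter group is then finite, so the Artin group is biautomatic by \cite{Charney}.
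\end{proof}

Question: Does the construction extend to all Artin groups whose irreducible spherical parabolic subgroups have rank at most two?

\begin{thebibliography}{99}
\bibitem{AloBri} J.~M. Alonso and M.~R. Bridson. Semihyperbolic groups. \textit{Proc. London Math. Soc.} 70 (1995).
\bibitem{AppSch} K.~I. Appel and P.~E. Schupp. Artin groups and infinite Coxeter groups. \textit{Invent. Math.} 72 (1983).
\bibitem{BCHMR} R. Blasco-Garc\'ia, M. Cumplido, D.~F. Holt, R. Morris-Wright and S. Rees. Rewriting in Artin groups without $A_3$ or $B_3$ subdiagrams. arXiv:2412.12195.
\bibitem{BMS} M.~A. Blufstein, E.~G. Minian and I. Sadofschi Costa. Generalized small cancellation conditions, non-positive curvature and diagrammatic reducibility. arXiv:2006.13779.
\bibitem{BraCri} N. Brady and J. Crisp. Two-dimensional Artin groups with CAT(0) dimension three. \textit{Geom. Dedicata} 94 (2002).
\bibitem{BraMcC} T. Brady and J.~P. McCammond. Three-generator Artin groups of large type are biautomatic. \textit{J. Pure Appl. Algebra} 151 (2000).
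\bibitem{Charney} R. Charney. Artin groups of finite type are biautomatic. \textit{Math. Ann.} 292 (1992).
\bibitem{ChaDav} R. Charney and M.~W. Davis. The $K(\pi,1)$-problem for hyperplane complements associated to infinite reflection groups. \textit{J. Amer. Math. Soc.} 8 (1995).
\bibitem{ECHLPT} D.~B.~A. Epstein, J.~W. Cannon, D.~F. Holt, S.~V.~F. Levy, M.~S. Paterson and W.~P. Thurston. \textit{Word processing in groups}. Jones and Bartlett, 1992.
\bibitem{GerSho1} S.~M. Gersten and H.~B. Short. Small cancellation theory and automatic groups. \textit{Invent. Math.} 102 (1990).
\bibitem{GerSho2} S.~M. Gersten and H.~B. Short. Rational subgroups of biautomatic groups. \textit{Ann. of Math.} 134 (1991).
\bibitem{HaeHua} T. Haettel and J. Huang. New Garside structures and applications to Artin groups. arXiv:2305.11622.
\bibitem{HuaOsa1} J. Huang and D. Osajda. Large-type Artin groups are systolic. arXiv:1706.05473.
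\bibitem{HuaOsa2} J. Huang and D. Osajda. Metric systolicity and two-dimensional Artin groups. arXiv:1710.05157.
\bibitem{HuaOsa3} J. Huang and D. Osajda. Helly meets Garside and Artin. \textit{Invent. Math.} 225 (2021).
\bibitem{JanSwi} T. Januszkiewicz and J. \'Swi\c{a}tkowski. Simplicial nonpositive curvature. \textit{Publ. Math. IH\'ES} 104 (2006).
\bibitem{McCWis} J.~P. McCammond and D.~T. Wise. Fans and ladders in small cancellation theory. \textit{Proc. London Math. Soc.} 84 (2002).
\bibitem{MOP} Z. Munro, D. Osajda and P. Przytycki. 2-dimensional Coxeter groups are biautomatic. \textit{Proc. Roy. Soc. Edinburgh Sect. A}, doi:10.1017/prm.2021.11.
\bibitem{Soergel} M. Soergel. Systolic complexes and group presentations. arXiv:2105.01345.
\end{thebibliography}
\end{document}
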